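\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\kk}{\Bbbk}
\newcommand{\Kh}{\mathrm{Kh}}
\newcommand{\Lee}{\mathrm{Lee}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cSL}{\mathcal{S}^{\mathrm{Lee}}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\br}[1]{\langle\!\langle #1\rangle\!\rangle}
\newcommand{\tn}[1]{\|#1\|}

\title[Skein lasagna modules and the Thurston norm]
{Local infinite-dimensionality and the Thurston norm in Khovanov skein lasagna modules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Khovanov skein lasagna module of a 4-manifold is graded by two integers and a homology class. Manolescu, Walker and Wedrich asked whether its homogeneous components are finite-dimensional when the manifold is simply connected. We show that the answer is negative already for the trace of the 0-framed trefoil.

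If a link lies on the boundary of a handlebody with twisted handles, then its top Khovanov homology is generated by surfaces inside the handlebody. This fact also implies that for an irreducible 3-manifold $M$ the lasagna $s$-invariants of $M\times[0,1]$ and of $M\times S^1$ determine the Thurston norm of $M$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The skein lasagna module of a 4-manifold}

Let $X$ be a compact oriented smooth 4-manifold and let $\ell\subset\partial X$ be a framed oriented link. Throughout the paper the ground field $\kk$ is $\QQ$ or $\FF_2$. A \emph{lasagna filling} of $(X,\ell)$ consists of disjoint input balls $B_i$ inside $X$, a framed oriented surface $\Sigma$ in their complement, bounded by $\ell$ and by links $L_i\subset\partial B_i$, and labels $v_i$ in the Khovanov homologies $\Kh(L_i)$.

The \emph{skein lasagna module} $\cS(X;\ell)$ of Morrison, Walker and Wedrich~\cite{MoWW} is spanned by fillings modulo isotopy, multilinearity and the following relation: the part of a filling inside a ball may be replaced by the class that it induces in the Khovanov homology of its boundary link. An empty link $\ell$ is omitted from notations. There is a decomposition
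\[
\cS(X)=\bigoplus_{i,j\in\ZZ}\ \bigoplus_{\alpha\in H_2(X)}\cS^{i,j}(X;\alpha),
\]
where $\alpha=[\Sigma]$, $i$ is the total homological degree of the labels, and $j$ is their total $q$-degree plus $\chi(\Sigma)$.

We use the conventions of~\cite{Kh} for $\Kh$. The module $\cS^2_0(X)$ of~\cite{MoWW,MN,RW} is our $\cS(-X)$ up to a regrading. We only meet classes with $\alpha\cdot\alpha=0$, for which this regrading affects nothing but the signs of degrees.

\subsection{The local finiteness problem}

The module is called \emph{locally finite-dimensional} if all of its homogeneous components have finite dimension. This property is needed in order to define its graded Euler characteristic. It holds for the 4-ball, where $\cS(B^4;\ell)=\Kh(\ell)$, and for $S^2\times B^2$ by~\cite{MN}. It holds trivially for $S^2\times S^2$, whose rational module vanishes~\cite{SZ,RW}.

Manolescu, Walker and Wedrich~\cite{MaWW} found that local finiteness fails for $S^1\times B^3$ with sufficiently many longitudes in the boundary. Their example depends on the presence of a 1-handle, and they asked whether the module of a \emph{simply connected} 4-manifold is always locally finite-dimensional. To our knowledge, this question has remained open.

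\subsection{A summary of the results and the layout of the paper}

We answer the question in the negative. The counterexample has a single 2-handle and no boundary link: it is the trace $X$ of the 0-framed left-handed trefoil. In the conventions of~\cite{MoWW} this is the neighborhood of a cusp fiber of an elliptic surface. It contains a torus, and we prove that the unions of its parallel copies span an infinite-dimensional subspace of $\cS^{0,0}(X;\alpha)$ for every $\alpha$.

The counterexample is the case $M=T^2\times[0,1]$ of a general estimate: the $q$-degree of a filling of a thickened 3-manifold $M$ is controlled by the Thurston norm of $M$. As a result, the lasagna $s$-invariants of Ren and Willis~\cite{RW} of $M\times[0,1]$ and of $M\times S^1$ determine this norm. The genus bounds which follow are known from the work of Gabai~\cite{Ga1} and Kronheimer~\cite{Kr}. The new statement is that Khovanov homology attains them. Local finiteness for \emph{closed} simply connected manifolds, and for $\mathfrak{gl}_N$ with $N>2$, is not settled here.

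Our method comes from Rozansky's construction of homology for links in $S^2\times S^1$~\cite{Ro}. By sliding cups through a torus braid, he showed that the top homological degrees of its complex contain only tangles without through strands. Thus a twist cuts the strands which pass through it. Willis~\cite{Wi} extended the construction to several handles, and it has been applied to 4-manifolds in~\cite{MMSW,SZ,RSWWZ,MS}. We cut all handles of a handlebody in this way, and find that the top homology of a link on its boundary is generated by surfaces which exist in three dimensions.

Two earlier works are close to this step. Ren and Willis~\cite{RW} used extreme homological degrees of cables to prove non-vanishing of lasagna modules of traces with negative framings. Hogancamp, Rose and Wedrich~\cite{HRW} related constructions of Rozansky's type to the skein modules of surfaces in 3-manifolds introduced in~\cite{AF}.

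Sections~\ref{s:top} and~\ref{s:kh} fix notations and state the facts that we quote. Section~\ref{s:res} contains the results. In Section~\ref{s:las} we deduce the statements about lasagna modules from the description of the top homology, and in Section~\ref{s:tw} we prove that description. The Appendix constructs the linear functionals used in Section~\ref{s:las}.

\section{Links on handlebodies}\label{s:top}

\subsection{Flat tangles and twists}

All tangles are framed, and diagrams carry the blackboard framing. A tangle is \emph{flat} if it has neither crossings nor closed components. A flat $(n,n)$-tangle factors as $\lambda=c\circ c'$, where $c'$ reduces $n$ strands to $t$ strands by caps and $c$ restores them by cups. The number $t$ is the \emph{through degree} of $\lambda$; it has the parity of $n$. If $t=0$, then $\lambda$ is called \emph{split}. In this case $\lambda=a\circ b^*$, where $a,b$ are crossingless matchings of $n$ points and $b^*$ is $b$ turned upside down.

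Let $T_n$ be the framed braid formed by $n$ parallel strands on a ribbon with one right-handed full twist. Cups slide along the ribbon, so there is a framed isotopy
\begin{equation}\label{eq:slide}
T_n\circ c\approx c\circ T_t .
\end{equation}

\subsection{Twisted embeddings of a handlebody}

Let $H\subset S^3$ be a handlebody and let $D_1,\dots,D_g$ be disks which cut it into a ball. For each $i$ choose a small rectangle in $\partial H$ crossed by $\partial D_i$. A \emph{handlebody link} is a closed 1-manifold $L\subset\partial H$, framed by $\partial H$, which meets $\partial D_i$ only within the rectangle and consists there of $n_i$ parallel arcs. Any closed 1-manifold in $\partial H$ can be moved into this position. We call $L$ \emph{even} if all $n_i$ are even.

For a list $\tau=(\tau_1,\dots,\tau_g)$ of $(n_i,n_i)$-tangles, let $L(\tau)$ be the result of inserting them into the rectangles. For a list $m=(m_1,\dots,m_g)$ of positive integers, re-embed $H$ in $S^3$ with $m_i$ right-handed full twists along $D_i$. The image of $L$ is
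\[
L^m=L(T_{n_1}^{m_1},\dots,T_{n_g}^{m_g}).
\]
If $L$ is oriented and null-homologous in $H$, then it is even. Moreover, $L^m$ then has zero writhe, since it bounds a chain inside the handlebody, while its framing push-off may be placed outside.

\subsection{Standard surfaces}\label{ss:std}

If all tangles in a list $\lambda$ are split, then $L(\lambda)$ lies on $\partial H$ and avoids the disks $D_i$. Hence it lies on a sphere and is a 0-framed unlink.

Let $L$ be even and let $b=(b_1,\dots,b_g)$ be crossingless matchings of $n_1,\dots,n_g$ points. We associate with $b$ two surfaces.

The surface $F_b\subset H$ is bounded by $L$. Draw $b_i$ in $D_i$ and take the bands $b_i\times[-1,1]$ in a neighborhood $D_i\times[-1,1]$. The ends of the bands and the remaining arcs of $L$ form circles on the boundary of the complementary ball. Fill these circles with disjoint disks.

The surface $\Sigma_b\subset B^4$ is bounded by $L^m$ and is given by a movie. Create the unlink $L(b_i\circ b_i^*)$ by births of circles and an isotopy. Use~\eqref{eq:slide} to move each $b_i\circ b_i^*$ to $T_{n_i}^{m_i}\circ b_i\circ b_i^*$. Finally, turn $b_i\circ b_i^*$ into the identity tangle by $n_i/2$ saddles.

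Both surfaces are assembled from the same disks and bands, so there is a homeomorphism
\begin{equation}\label{eq:homeo}
\Sigma_b\cong F_b\qquad\text{extending the identification } L^m=L .
\end{equation}
These surfaces have no closed components. They need not be orientable.

\subsection{Thickened 3-manifolds and traces}\label{ss:trace}

A compact connected oriented 3-manifold $M$ with $\partial M\neq\emptyset$ is obtained from some $H$ by attaching 2-handles along an oriented handlebody link $K=K_1\cup\dots\cup K_p$. Put $I=[0,1]$. Then $M\times I$ is $H\times I$ with 4-dimensional 2-handles attached along $K$.

Let $X_m$ be the \emph{trace} of $K^m$, that is, $B^4$ with 2-handles attached along this framed link. Push the interior of the twisted handlebody into $B^4$ and thicken it. This gives an embedding $(H\times I,\partial H\times I)\subset(B^4,S^3)$, which extends over the 2-handles:
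\begin{equation}\label{eq:emb}
M\times I\subset X_m,\qquad
H_2(M)=\ker\bigl(\ZZ^p\to H_1(H)\bigr)\subset\ZZ^p=H_2(X_m).
\end{equation}
The intersection form of $X_m$ vanishes on $H_2(M)$.

A \emph{cable} $L$ of a framed link is a union of parallel copies of its components, and $|L|$ is the total number of copies. Cables of $K$ are again handlebody links. An orientation $o$ of $L$ has a class $[o]\in\ZZ^p$, which counts the copies of each component with signs. If a surface $\Sigma$ is bounded by a cable, then $\hat\Sigma$ denotes the closed surface obtained by adding parallel cores of the 2-handles.

The \emph{Thurston norm} $\tn{\gamma}$ of $\gamma\in H_2(M)$ is the least value of $-\chi(F')$, where $F$ runs over closed oriented embedded surfaces of class $\gamma$ and $F'$ is $F$ without its spheres. It is even, and it extends to a seminorm on $H_2(M;\mathbb{R})$~\cite{Th}.

\subsection{The punctured torus}\label{ss:torus}

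Let $P\subset S^3$ be a disk with two untwisted bands whose feet alternate. We draw it face up, one band passing once over the other. Take $H=P\times[-1,0]$ and identify $P$ with $P\times\{0\}$. The disks $D_1,D_2$ cut the bands, and the rectangles lie in $P$ next to the crossing of the bands.

If $K\subset P$ is parallel to $\partial P$, then $M=T^2\times I$. The knot $K^m$ is the 0-framed boundary of a plumbing of two twisted annuli, and $K^{(1,1)}$ is the left-handed trefoil. The group $H_2(X_m)=H_2(M)=\ZZ$ is generated by the torus $T^2$.

\section{Khovanov homology and lasagna modules}\label{s:kh}

\subsection{The deformed complex of a framed tangle}

Let $u$ be a variable of $q$-degree $-2$. We work in Bar-Natan's category~\cite{BN} of dotted cobordisms over $\kk[u]$. A dot $x$ has $q$-degree $-2$ and satisfies
\[
x^2=u^2\quad\text{if }\kk=\QQ,\qquad\qquad x^2=ux\quad\text{if }\kk=\FF_2 .
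\]
As in~\cite{Ro}, the complex $\br{\tau}$ of an unoriented tangle diagram is graded symmetrically: the two resolutions of a crossing have bidegrees $(-\frac12,-\frac12)$ and $(\frac12,\frac12)$, the first entry being homological. For a positive braid generator the identity resolution comes first.

Framed isotopies induce degree-preserving homotopy equivalences. A positive kink shifts the homological degree by $-\frac12$. The complex of a diagram with $c$ crossings lies in homological degrees at most $c/2$.

Let $\Kh_u(L)$ be the homology of $\br{L}$. Setting $u=0$ in the complex gives $\Kh(L)$, with its usual bigrading if $L$ is oriented and has zero writhe. Setting $u=1$ gives the filtered homology of~\cite{Lee} or~\cite{Tu}, which we denote $\Lee(L)$ in both cases. The part of $\Lee(L)$ of filtration degree at least $j$ is the image of the part of $\Kh_u(L)$ of $q$-degree at least $j$.

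A movie of a dotted cobordism, orientable or not, induces a chain map over $\kk[u]$. We denote the map by the same letter as the cobordism. In particular, a standard surface with $d$ dots determines a class
\begin{equation}\label{eq:deg}
\Sigma_b\in\Kh_u^{0,\;\chi(F_b)-2d}(L^m).
\end{equation}
For oriented cobordisms the signs of these maps can be chosen so that both specializations are the functorial theories used in lasagna modules~\cite{Bl,BHPW,RW}. We always make this choice for oriented cobordisms.

\subsection{Canonical generators}

The space $\Lee(L)$ has a basis $\fs_o$ indexed by orientations $o$ of $L$~\cite{Lee,Tu}. If $(L,o)$ has zero writhe, then $\fs_o$ has homological degree zero. For a dotted cobordism $\Sigma$ from $L$ to $L'$ without closed components,
\begin{equation}\label{eq:can}
\Sigma(\fs_o)=\sum_O c_O\,\fs_{O|L'},
\end{equation}
where $O$ runs over the orientations of $\Sigma$ extending $o$. If there are no dots, then all $c_O$ are non-zero. A dot multiplies $c_O$ by one of the two eigenvalues of $x$. The eigenvalue depends only on the orientation of the dotted component, and it changes when that orientation is reversed.

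This is the computation of~\cite[Proposition~4.1]{Ra}. It is done one elementary move at a time, and it applies to unoriented movies, because a saddle incompatible with $o$ multiplies two orthogonal idempotents and annihilates $\fs_o$.

\subsection{The 2-handle formula}

Let $W$ be $B^4$ or $H\times I$ and let $X$ be $W$ with 2-handles attached along a link with $p$ components. Fix $\alpha\in H_2(X)\subset\ZZ^p$. An \emph{$\alpha$-cable} is an oriented cable of class $\alpha$. We fix one for each possible list of numbers of copies.

There are three types of cobordisms between $\alpha$-cables. A cobordism $\beta$ braids the copies of a component and respects their orientations. A cobordism $\psi_0$ creates two adjacent oppositely oriented copies by means of the annulus between them. A cobordism $\psi_1$ is the same annulus with a dot.

\begin{theorem}[\cite{MN} for $W=B^4$, \cite{MaWW} in general]\label{th:handle}
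The addition of cores identifies $\cS(X;\alpha)$ with the quotient of $\bigoplus_L\cS(W;L)$, the sum going over $\alpha$-cables, by the span of the elements
\begin{equation}\label{eq:rel}
\beta(v)-v,\qquad \psi_0(v),\qquad \psi_1(v)-v .
\end{equation}
An element of $\cS(W;L)$ of bidegree $(i,j)$ acquires the bidegree $(i,j+|L|)$.
\end{theorem}

\subsection{The Lee lasagna module}

In this subsection $\kk=\QQ$. Fillings with labels in $\Lee(L_i)$ define the module $\cSL(X;\ell)$. The \emph{degree} of such a filling is $\chi(\Sigma)$ plus the filtration degrees of its labels, a dot contributing $-2$. Fillings of degree at least $d$ span a subspace $\cF^d$. The $q$-degree modulo 4 is a grading compatible with this filtration. If $\ell=\emptyset$, then all degrees are even.

Put $e_\pm=(1\pm x)/2$. A filling is \emph{colored} if $\Sigma=\Sigma_+\sqcup\Sigma_-$, every component of $\Sigma_\pm$ carries $e_\pm$, and the labels are the canonical generators for the orientation of $\Sigma_+\sqcup(-\Sigma_-)$.

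\begin{theorem}[{\cite[Section~4]{RW}}]\label{th:RW}
The module $\cSL(X;\ell)$ has a basis $y_{\beta_+,\beta_-}$ indexed by the pairs of classes in $H_2(X,\ell)$ such that $\partial\beta_\pm=[\ell_\pm]$ for some decomposition $\ell=\ell_+\sqcup\ell_-$. A colored filling is a non-zero multiple of $y_{[\Sigma_+],[\Sigma_-]}$, and all pairs arise from colored fillings. For a closed colored surface without input balls the multiple is
\begin{equation}\label{eq:closed}
(1/2)^{\chi(\Sigma_+)/2}\,(-1/2)^{\chi(\Sigma_-)/2}.
\end{equation}
\end{theorem}

For a class with $\alpha\cdot\alpha=0$, the lasagna $s$-invariant of~\cite{RW} is
\[
s(X;\alpha)=-\sup\{d\mid y_{\alpha,0}\in\cF^d\}\in\ZZ\cup\{-\infty\}.
\]
We will apply it to manifolds which admit orientation-reversing diffeomorphisms, so the difference in orientation conventions is immaterial.

\section{Results}\label{s:res}

\subsection{The top homology of a twisted handlebody link}

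\begin{theorem}\label{th:top}
Let $L$ be an even handlebody link. Suppose that one of two conditions holds:
\begin{enumerate}
\item[(a)] all $m_i$ exceed a certain number depending on $L$;
\item[(b)] $H$ is the handlebody of subsection~\ref{ss:torus}, $L\subset P$ and $m_1,m_2\geq1$.
\end{enumerate}
Then $\Kh_u(L^m)$ vanishes in positive homological degrees, and in degree zero it is generated over $\kk[u]$ by the dotted standard surfaces $\Sigma_b$.
\end{theorem}

We say that $m$ is \emph{sufficient} for $L$ if the conclusion of this theorem holds. In case~(b) one and the same $m$ is sufficient for all even cables of $K$. This is what allows us to work with a fixed 4-manifold.

\subsection{A simply connected manifold without local finiteness}

\begin{theorem}\label{th:inf}
Let $X_m$ be one of the knot traces of subsection~\ref{ss:torus}, for example, the trace of the 0-framed left-handed trefoil. Let $\alpha\in H_2(X_m)=\ZZ$. For $n=|\alpha|,|\alpha|+2,\dots$ let $\Theta_n$ be the union of $n$ parallel copies of the torus, oriented so that $[\Theta_n]=\alpha$. Then the elements $\Theta_n\in\cS^{0,0}(X_m;\alpha)$ are linearly independent. In particular,
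\[
\dim_\kk\cS^{0,0}(X_m;\alpha)=\infty .
\]
\end{theorem}

The classes $\Theta_n$ are defined over $\ZZ$, so the corresponding component of the integral module has infinite rank.

\subsection{The Thurston norm}

From now on $M$ is a compact connected oriented 3-manifold, with or without boundary, in which every embedded sphere is null-homologous. Irreducible manifolds have this property.

\begin{theorem}\label{th:taut}
Let $F\subset M$ be a closed oriented surface with $-\chi(F)=\tn{[F]}$, such that no non-empty union of its components is null-homologous. Then $F$ is a non-zero element of $\cS(M\times I)$.
\end{theorem}

\begin{theorem}\label{th:norm}
Let $\kk=\QQ$ and let $Y$ be $M\times I$ or $M\times S^1$. Then $s(Y;0)=0$. If a non-zero class $\alpha\in H_2(M)$ has a norm-minimizing representative with $c$ components, then for all $n\geq1$
\[
n\tn{\alpha}+2\;\leq\; s(Y;n\alpha)\;\leq\; n\tn{\alpha}+2c .
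\]
In particular, $\tn{\alpha}=\lim_{n\to\infty}s(Y;n\alpha)/n$.
\end{theorem}

Thus there are closed 4-manifolds with indefinite intersection form, such as $T^4$, whose invariant $s(Y;0)$ is finite.

According to Gabai~\cite{Ga3}, the 0-surgery $M$ on a non-trivial knot is irreducible, and a capped Seifert surface of minimal genus is norm-minimizing in it. Hence we get the following.

\begin{corollary}
If $M$ is the 0-surgery on a non-trivial knot of Seifert genus $g$ and $\alpha$ generates $H_2(M)$, then $s(M\times S^1;\alpha)=2g$.
\end{corollary}

\section{Proofs of the properties of lasagna modules}\label{s:las}

\subsection{Evaluation functionals}

The following lemma is proved in the Appendix.

\begin{lemma}\label{lm:phi}
Let $X$ be the trace of a framed link in $S^3$ and let $\alpha,\gamma\in H_2(X)$. There exist linear functionals $\varphi_\gamma\colon\Lee(L)\to\kk$, one for each $\alpha$-cable $L$, with three properties:
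\begin{enumerate}
\item $\varphi_\gamma(\fs_o)\neq0$ if and only if $[o]=\gamma$;
\item together they annihilate the elements~\eqref{eq:rel}, taken in Lee homology;
\item let $\Sigma\subset B^4$ be an orientable dotted surface without closed components, bounded by the unoriented link $L$, and let all components of $\hat\Sigma$ have zero self-intersection. If one of them is a null-homologous sphere without dots, then $\varphi_\gamma(\Sigma)=0$.
\end{enumerate}
\end{lemma}

We apply $\varphi_\gamma$ to $\Kh_u(L)$ by setting $u=1$. Let $\Sigma\subset B^4$ be a surface bounded by $L$, with neither dots nor closed components. Property~(1) and equation~\eqref{eq:can} imply
\begin{equation}\label{eq:count}
\begin{aligned}
\varphi_\gamma(\Sigma)&=0&&\text{if no orientation of $\hat\Sigma$ has class $\gamma$},\\
\varphi_\gamma(\Sigma)&\neq0&&\text{if exactly one orientation of $\hat\Sigma$ has class $\gamma$}.
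\end{aligned}
\end{equation}

\subsection{The Thurston norm as a bound on the $q$-degree}

In this subsection $\partial M\neq\emptyset$, the notations are those of subsection~\ref{ss:trace}, and $\alpha,\gamma\in H_2(M)$. An $\alpha$-cable $L$ of $K$ is null-homologous in $H$, so it is even and $L^m$ has zero writhe.

\begin{proposition}\label{pr:est}
Let $m$ be sufficient for an $\alpha$-cable $L$. If $v\in\Kh_u^{0,j}(L^m)$ and $\varphi_\gamma(v)\neq0$, then $j+|L|\leq-\tn{\gamma}$.
\end{proposition}

\begin{proof}
The element $v$ is a combination of dotted standard surfaces multiplied by powers of $u$, and $u$ has negative degree. In view of~\eqref{eq:deg}, there is a surface $\Sigma_b$ with $d$ dots such that
\[
\varphi_\gamma(\Sigma_b)\neq0,\qquad j+|L|\leq\chi(F_b)+|L|-2d=\chi(\hat F_b)-2d .
\]
By~\eqref{eq:can} and property~(1), $\hat\Sigma_b$ has an orientation of class $\gamma$.

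The homology class of a component of $\hat\Sigma_b$ or of $\hat F_b$ is determined by the oriented cores that it contains. Therefore the homeomorphism~\eqref{eq:homeo} preserves the classes of components. It follows that $\hat F_b\subset M$ is an oriented embedded surface of class $\gamma$, that all components of $\hat\Sigma_b$ have zero self-intersection, and that all spheres among them are null-homologous.

By property~(3), each of these spheres carries a dot. Hence $\chi(\hat F_b)-2d$ does not exceed the Euler characteristic of $\hat F_b$ with its spheres removed. The latter is at most $-\tn{\gamma}$.
\end{proof}

In the extreme degree allowed by this proposition, the functionals descend to the undeformed homology.

\begin{proposition}\label{pr:desc}
Let $m$ be sufficient for every member of a set $\mathcal{L}$ of $\alpha$-cables. There is a linear functional $\bar\varphi_\gamma$ on $\bigoplus_{L\in\mathcal{L}}\Kh(L^m)$ which annihilates all elements~\eqref{eq:rel} involving only the cables of $\mathcal{L}$, and which satisfies
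\begin{equation}\label{eq:desc}
\bar\varphi_\gamma(v|_{u=0})=\varphi_\gamma(v)\qquad\text{for }v\in\Kh_u^{0,\,-\tn{\gamma}-|L|}(L^m).
\end{equation}
\end{proposition}

\begin{proof}
Since $\Kh_u(L^m)$ vanishes in homological degree one, multiplication by $u$ yields exact sequences
\[
\Kh_u^{0,j+2}(L^m)\xrightarrow{\ u\ }\Kh_u^{0,j}(L^m)\longrightarrow\Kh^{0,j}(L^m)\longrightarrow0 .
\]
For $j=-\tn{\gamma}-|L|$, Proposition~\ref{pr:est} says that $\varphi_\gamma$ vanishes on the image of the first map. Thus~\eqref{eq:desc} defines $\bar\varphi_\gamma$ in this bidegree. In all other bidegrees we set $\bar\varphi_\gamma=0$.

The elements~\eqref{eq:rel} with homogeneous $v$ are homogeneous for the shifted bidegree $(i,j+|L|)$, so only those of shifted bidegree $(0,-\tn{\gamma})$ matter. In this case $v$ has homological degree zero, and it lifts to $\Kh_u$ by the exact sequence. Cobordism maps commute with both specializations of $u$, so the claim follows from property~(2).
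\end{proof}

\subsection{Non-vanishing of surfaces}

\begin{proof}[Proof of Theorem~\ref{th:inf}]
Here $M=T^2\times I$ is irreducible, its Thurston norm is zero, and $H_2(M)=H_2(X_m)=\ZZ$. By Theorem~\ref{th:top}(b), $m$ is sufficient for all $\alpha$-cables. Hence Proposition~\ref{pr:desc} and Theorem~\ref{th:handle} produce functionals
\[
\bar\varphi_\gamma\colon\cS^{0,0}(X_m;\alpha)\to\kk,\qquad\gamma\in\ZZ .
\]
The filling $\Theta_n$ is obtained by adding cores to $n$ punctured tori in $B^4$. It has no orientation of class $\gamma>n$ and exactly one orientation of class $n$. By~\eqref{eq:count} and~\eqref{eq:desc},
\[
\bar\varphi_\gamma(\Theta_n)=0\quad\text{for }\gamma>n,\qquad\qquad\bar\varphi_n(\Theta_n)\neq0 .
\]
If $n$ is the largest index occurring in a non-trivial linear combination of these fillings, then $\bar\varphi_n$ does not vanish on that combination.
\end{proof}

If $M$ is closed, let $M^\circ$ be $M$ without an open ball. The manifolds $M$ and $M^\circ$ have the same second homology and the same Thurston norm, and spheres in $M^\circ$ are still null-homologous. Fillings of $M\times I$ can be moved into $M^\circ\times I$, because generically they miss an arc $\{\mathrm{pt}\}\times I$.

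\begin{proof}[Proof of Theorem~\ref{th:taut}]
Put $\alpha=\gamma=[F]$ and assume first that $\partial M\neq\emptyset$. Move $F$ so that it meets the 2-handles of $M\times I$ in parallel cores. The rest of it is a surface $\Sigma\subset H\times I$ bounded by an $\alpha$-cable. It has no closed components, since those would be null-homologous.

Suppose that $F=0$ in $\cS(M\times I)$. By Theorem~\ref{th:handle}, $\Sigma$ is a finite sum of elements~\eqref{eq:rel} in $\bigoplus_L\cS(H\times I;L)$. Use Theorem~\ref{th:top}(a) to choose $m$ sufficient for the finitely many cables which occur. The embedding $H\times I\subset B^4$ induces maps $\cS(H\times I;L)\to\Kh(L^m)$ which commute with $\beta$, $\psi_0$ and $\psi_1$. Hence $\bar\varphi_\gamma(\Sigma)=0$.

On the other hand, $\chi(F)=-\tn{\gamma}$, so $\bar\varphi_\gamma(\Sigma)=\varphi_\gamma(\Sigma)$. The group $H_2(M)$ has no torsion, so the assumption about components means that exactly one orientation of $F$ has class $\gamma$. This contradicts~\eqref{eq:count}.

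Now let $M$ be closed. A generic isotopy of a filling of $M\times I$ crosses the arc $\{\mathrm{pt}\}\times I$ finitely many times. Each crossing changes a filling $G$ of $M^\circ\times I$ by tubing it to a copy $S$ of the sphere $\partial M^\circ$. Therefore $\cS(M\times I)$ is the quotient of $\cS(M^\circ\times I)$ by these changes (compare with the 3-handle formula of~\cite{MaWW}). By neck cutting, the differences lie in the span of the elements
\begin{equation}\label{eq:sph}
G\sqcup S,\qquad (G\sqcup\dot S)-G,
\end{equation}
where $\dot S$ is $S$ with a dot. We add them to the list~\eqref{eq:rel} and repeat the previous argument for $M^\circ$. It remains to check that $\bar\varphi_\gamma$ annihilates them.

We may take $S$ to be a parallel copy of $\partial M^\circ$ in the level $M^\circ\times\{0\}$. It consists of two cores of each 2-handle and of a planar surface $S_0$ parallel to $\partial H$ minus a neighborhood of $K$. Adding $S$ to $G$ amounts to applying a cobordism in $S^3\times I$, namely the union of $S_0$ and the identity cobordism of the cable of $G$. Thus the lifting argument of Proposition~\ref{pr:desc} reduces the check to Lee homology. There it is Lemma~\ref{lm:sph} of the Appendix.
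\end{proof}

\subsection{Fillings of $M\times I$ and of $M\times S^1$}

In this subsection $\kk=\QQ$.

\begin{proposition}\label{pr:fill}
Let $Y$ be $M\times I$ or $M\times S^1$ and let $\beta_\pm\in H_2(M)$. If a filling of $Y$ of degree $d$ has a non-zero coefficient at $y_{\beta_+,\beta_-}$, then $d\leq-\tn{\beta_+-\beta_-}$.
\end{proposition}

\begin{proof}
Put $\alpha=\beta_++\beta_-$ and $\gamma=\beta_+-\beta_-$. The filling has class $\alpha$.

Let $Y=M\times I$. If $M$ is closed, replace it by $M^\circ$. Move the input balls into $H\times I$ and make the surface meet the 2-handles in parallel cores. The cores are bounded by an $\alpha$-cable $L$. Choose $m$ sufficient for $L$.

The embedding~\eqref{eq:emb} takes distinct basis elements of $\cSL(M\times I)$ to distinct basis elements of $\cSL(X_m)$. Within $X_m$ we enclose the part of the filling inside $B^4$ and obtain $v\in\Lee(L^m)$ of filtration degree at least $d-|L|$. In the Appendix $\varphi_\gamma(v)$ is defined as the coefficient at $y_{\beta_+,\beta_-}$, so it is non-zero. Orientations of class $\gamma$ have zero writhe, hence only the component of $v$ of homological degree zero contributes. Now Proposition~\ref{pr:est} gives $d\leq-\tn{\gamma}$.

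Let $Y=M\times S^1$. Cut the filling along a generic fiber, which meets its surface in a link $\ell$. We get an element $A$ of degree $d$ in the algebra $\cSL(M\times I;-\ell\sqcup\ell)$, whose product is the stacking of cylinders. The algebra $\Lambda=\cSL(M\times I)$ is the group algebra of the free abelian group $H_2(M)\oplus H_2(M)$. This follows from~\eqref{eq:closed}, because any two classes are represented by closed surfaces in different levels.

For a decomposition $c$ of the form $\ell=\ell_+\sqcup\ell_-$, let $e_c$ be the corresponding colored cylinder $\ell\times I$. These elements are orthogonal idempotents with sum $1$. Let $C$ be the set of decompositions in which both parts are null-homologous in $M$. By Theorem~\ref{th:RW}, $e_cAe_{c'}=0$ if exactly one of $c,c'$ belongs to $C$.

For $c\in C$ choose multiples of colored fillings, $p_c$ from $\emptyset$ to $\ell$ and $r_c$ from $\ell$ to $\emptyset$, which induce $c$ and satisfy $r_cp_c=1$. The element $p_cr_c$ is a non-zero idempotent proportional to a basis element, so it equals $e_c$. Consider the matrix $\mathbf{A}=(r_cAp_{c'})_{c,c'\in C}$ over $\Lambda$. The entries of $\mathbf{A}^n$ are $r_cA^np_{c'}$, and they lie in $\cF^{nd-N}$ for a constant $N$.

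Now glue the ends of the cylinder. The closure of $e_cAe_{c'}$ is zero for $c\neq c'$. For $c=c'\notin C$ it involves only pairs of classes outside $H_2(M)\oplus H_2(M)$, because one of the two classes intersects the fiber non-trivially. For $c=c'\in C$ it equals $r_cAp_c$. Hence the coefficient of the original filling at $y_{\beta_+,\beta_-}$ is that of $\operatorname{tr}\mathbf{A}$.

Choose a linear function $\omega$ on $H_2(M;\mathbb{R})$ such that $\omega\leq\tn{\cdot}$ and $\omega(\gamma)=\tn{\gamma}$. For $f\in\Lambda$ let $\nu(f)$ be the maximum of $\omega(\delta_+-\delta_-)$ over the elements $y_{\delta_+,\delta_-}$ occurring in $f$. Then $-\nu$ is a valuation, and we extend it to an algebraic closure of the fraction field of $\Lambda$.

By the first part of the proof, $\nu\leq-nd+N$ on the entries of $\mathbf{A}^n$. If $\mu$ is an eigenvalue of $\mathbf{A}$, then by looking at a coordinate of its eigenvector with the largest $\nu$ we find $n\nu(\mu)\leq-nd+N$. This holds for all $n$, so $\nu(\mu)\leq-d$. Therefore $\tn{\gamma}\leq\nu(\operatorname{tr}\mathbf{A})\leq-d$.
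\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:norm}]
The empty filling represents $y_{0,0}$ and has degree zero. Together with Proposition~\ref{pr:fill} this gives $s(Y;0)=0$.

Let $\alpha\neq0$ and suppose that $y_{\alpha,0}\in\cF^d$ with $d$ even. Choose a connected closed surface $\Sigma\subset M\times I$ of class $\alpha$, and let $\dot\Sigma$ be $\Sigma$ with a dot. Since $1=e_++e_-$ and $x=e_+-e_-$, both $\Sigma$ and $\dot\Sigma$ have non-zero coefficients at $y_{\alpha,0}$, while their sum is a non-zero multiple of $y_{\alpha,0}$. They are homogeneous of different degrees modulo 4. Hence both lie in $\cF^d$, and one of them lies in $\cF^{d+2}$. Proposition~\ref{pr:fill} yields $d+2\leq-\tn{\alpha}$. Applying this to $n\alpha$ we get the lower bound.

For the upper bound, discard the spheres from the norm-minimizing surface. Each remaining component $F_i$ has a neighborhood $F_i\times D^2$ in $Y$. Choose a map $f_i\colon F_i\to S^1$ surjective on fundamental groups. The equation $z^n=f_i$ defines a connected $n$-fold cover of $F_i$ embedded in $F_i\times\partial D^2$. Its normal bundle is trivial, because its self-intersection is zero. The union of these covers, each carrying $e_+$, is a non-zero multiple of $y_{n\alpha,0}$ of degree at least $-n\tn{\alpha}-2c$.
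\end{proof}

\section{Properties of the complex of a twisted handlebody link}\label{s:tw}

\subsection{A special complex of a full twist}

We use two standard properties of complexes of tangles. First, a closed circle may be removed at the cost of shifts of the $q$-degree alone. Second, a composition $\br{\tau}\circ\mathbf{C}$ is an iterated cone of the complexes $\br{\tau\circ\lambda}$, where $\lambda$ runs over the terms of $\mathbf{C}$, and each of them may be replaced by a homotopy equivalent complex.

The next lemma is the homological part of Rozansky's estimate~\cite{Ro}. We include his cup sliding argument, because we need it over $\kk[u]$ and for all $n$.

\begin{lemma}\label{lm:tw}
For $m\geq1$ the complex $\br{T_n^m}$ is homotopy equivalent to a bounded complex of flat tangles, in which the tangles of through degree $t$ occur only in homological degrees at most $-mt^2/2$.
\end{lemma}

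\begin{proof}
For $m=1$ we use induction on $n$, the case $n=0$ being trivial. Write $T_n\approx J_n\circ(T_{n-1}\sqcup1)$, where in the braid $J_n$ the last strand encircles the others and has a positive kink.

Let $\lambda=c\circ c'$ be a term of the special complex of $T_{n-1}$ with through degree $t$. Its homological degree is at most $-t^2/2$. Second Reidemeister moves give
\[
J_n\circ(\lambda\sqcup1)\approx(c\sqcup1)\circ J_{t+1}\circ(c'\sqcup1).
\]
The braid $J_{t+1}$ has $2t$ positive crossings besides the kink. Its identity resolution has homological degree $-t-\frac12$. It contributes a tangle of through degree $t+1$ in homological degree at most
\[
-\tfrac12t^2-t-\tfrac12=-\tfrac12(t+1)^2 .
\]
Any other resolution has through degree at most $t-1$ and homological degree at most $t-\frac12$. It contributes tangles of through degree at most $t-1$ in homological degrees at most
\[
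-\tfrac12t^2+t-\tfrac12=-\tfrac12(t-1)^2 .
\]
This proves the case $m=1$.

Now we use induction on $m$. Let $\lambda=c\circ c'$ be a term of the special complex of $T_n^{m-1}$ with through degree $t$. By~\eqref{eq:slide}, we may replace $\br{T_n\circ\lambda}$ with the special complex of $T_t$ placed between $c$ and $c'$. A resulting term has through degree $t'\leq t$ and homological degree at most $-\frac12(m-1)t^2-\frac12t'^2\leq-\frac12mt'^2$.
\end{proof}

\subsection{Morphisms from split tangles}

Let $\eta_b\colon b\circ b^*\to\br{T_n^m}$ be the chain map of the movie used in subsection~\ref{ss:std}: the isotopy from $b\circ b^*$ to $T_n^m\circ b\circ b^*$ followed by $n/2$ saddles.

\begin{lemma}\label{lm:fac}
Up to homotopy, every chain map $a\circ b^*\to\br{T_n^m}$ of homological degree zero factors through $\eta_b$.
\end{lemma}

\begin{proof}
For any complex $\mathbf{C}$ of $(n,n)$-tangles, bending the cobordisms gives an isomorphism $\operatorname{Hom}(a,\mathbf{C}\circ b)\cong\operatorname{Hom}(a\circ b^*,\mathbf{C})$ up to a shift of the $q$-degree. It takes $f$ to the composition
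\[
a\circ b^*\xrightarrow{\ f\circ\mathrm{id}\ }\mathbf{C}\circ b\circ b^*\xrightarrow{\ \text{saddles}\ }\mathbf{C}.
\]
If $\mathbf{C}=\br{T_n^m}$, then the isotopy induces a homotopy equivalence $b\to\mathbf{C}\circ b$, and $f$ factors through it.
\end{proof}

\subsection{Cutting the handles}

\begin{proof}[Proof of Theorem~\ref{th:top}]
Let $\lambda=(\lambda_1,\dots,\lambda_g)$ be a list of flat tangles with through degrees $t_i$. The numbers $t_i$ are even, because $L$ is even. If they are all zero, then $L(\lambda)$ is a 0-framed unlink, and its homology is concentrated in degree zero. Otherwise we claim that
\begin{equation}\label{eq:claim}
\Kh_u(L(\lambda))\ \text{ vanishes in homological degrees }\ \geq\tfrac12\textstyle\sum_i m_it_i^2 .
\end{equation}

In case~(a), fix a diagram of the framed link $L$ in which the rectangles are disjoint and free of crossings. Let $c$ be its number of crossings. Then $L(\lambda)$ also has a diagram with $c$ crossings, while $\frac12\sum m_it_i^2\geq2\min m_i$. Hence~\eqref{eq:claim} holds if all $m_i$ exceed $c/4$.

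In case~(b), all crossings of $L(\lambda)$ lie at the place where one band passes over the other. Write $\lambda_i=c_i\circ c_i'$, the factor $c_i$ being the one which faces that place. Slide $c_i$ along its band to the other side of the crossing. This is a sequence of second Reidemeister moves, and afterwards the $i$-th band carries only $t_i$ strands at the crossing. The new diagram has $t_1t_2$ crossings, and~\eqref{eq:claim} follows from the inequality
\[
t_1t_2<t_1^2+t_2^2\leq m_1t_1^2+m_2t_2^2 .
\]
Note that the numbers $n_1,n_2$ do not enter it.

Now replace every twist in $\br{L^m}$ by its special complex from Lemma~\ref{lm:tw} and call the result $\mathbf{C}$. Filter $\mathbf{C}$ by the sum $h\leq0$ of the homological degrees within the special complexes. The subquotients are sums of complexes $\br{L(\lambda)}$ shifted by $h$, where $h\leq-\frac12\sum m_it_i^2$. The terms with $h=0$ form a subcomplex $\mathbf{C}_0$. They involve only split tangles, so the homology of $\mathbf{C}_0$ is concentrated in degree zero.

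The homology of a term with $h<0$ lies in negative degrees. This is clear if all $\lambda_i$ are split, and it follows from~\eqref{eq:claim} otherwise. Hence the same is true for $\mathbf{C}/\mathbf{C}_0$. The long exact sequence shows that $\mathbf{C}$ has no homology in positive degrees and that $H^0(\mathbf{C}_0)\to H^0(\mathbf{C})$ is surjective.

On a summand $\br{L(a_i\circ b_i^*)}$ of $\mathbf{C}_0$, the map to $\br{L^m}$ is induced by chain maps $a_i\circ b_i^*\to\br{T_{n_i}^{m_i}}$. By Lemma~\ref{lm:fac}, it factors through the map
\[
\Kh_u\bigl(L(b_i\circ b_i^*)\bigr)\longrightarrow\Kh_u(L^m)
\]
induced by all $\eta_{b_i}$. The homology of the unlink on the left is generated over $\kk[u]$ by dotted disks, and their images are the dotted surfaces $\Sigma_b$.
\end{proof}

\appendix

\section{Evaluation functionals on the Lee homology of cables}

\subsection{Characteristic two}

\begin{proof}[Proof of Lemma~\ref{lm:phi} for $\kk=\FF_2$]
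Put $\varphi_\gamma(\fs_o)=1$ if $[o]=\gamma$ and $\varphi_\gamma(\fs_o)=0$ otherwise. The eigenvalues of $x$ are $0$ and $1$, and all non-zero coefficients in~\eqref{eq:can} equal $1$. Hence $\beta(\fs_o)$ and $\psi_1(\fs_o)$ are canonical generators of class $[o]$, while $\psi_0(\fs_o)$ is a sum of two such generators. This proves~(2).

In the situation of~(3), the reversal of the sphere is a free involution on the orientations of $\Sigma$. It preserves their classes and the coefficients $c_O$, so the contributions to $\varphi_\gamma(\Sigma)$ cancel in pairs.
\end{proof}

\subsection{Characteristic zero}

Over $\QQ$ we have to compare the signs associated with different orientations of a cable $L$. For two adjacent copies of a component, let $\cup$ be the annulus which creates them, $\cap$ the annulus which removes them, and $\sigma$ the elementary braid cobordism which exchanges them. Grigsby, Licata and Wehrli~\cite{GLW} proved that in Bar-Natan's category, up to homotopy,
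\begin{equation}\label{eq:GLW}
\sigma=\varepsilon\,\mathrm{id}+\varepsilon'\,\cup\circ\,\cap\qquad\text{for some }\varepsilon,\varepsilon'\in\{\pm1\}.
\end{equation}
They consider cables of a knot. The proof is local along the two copies, and it is applied to cables of links in~\cite{RW}.

\begin{proof}[Proof of Lemma~\ref{lm:phi} for $\kk=\QQ$]
For any orientation $o$ of a cable $L$, the addition of oriented cores defines a map $\pi_o\colon\Lee(L)\to\cSL(X)$. By Theorem~\ref{th:RW}, $\pi_o(\fs_{o'})$ is a non-zero multiple of $y_{\beta_+,\beta_-}$, where
\[
\beta_++\beta_-=[o],\qquad\beta_+-\beta_-=[o'] .
\]
If $o$ is the orientation of an $\alpha$-cable, define $\varphi_\gamma$ as the coefficient of $\pi_o$ at $y_{(\alpha+\gamma)/2,(\alpha-\gamma)/2}$, or as zero if $\gamma\not\equiv\alpha\pmod2$. Property~(1) is immediate. Property~(2) holds because, after the addition of cores, $\beta$ becomes an isotopy, while $\psi_0$ and $\psi_1$ add a trivial sphere with zero or one dot.

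We claim that $\ker\pi_o$ does not depend on $o$. Namely, it is the sum $Z$ of the images of the maps $\cup$ over all pairs of adjacent copies.

If two adjacent copies are oriented oppositely by $o$, then $\pi_o\circ\cup=0$ as above. If they are oriented in the same way, then $\pi_o\circ\sigma=\pi_o$. In this case $\cap(\fs_o)=0$ by~\eqref{eq:can}, while $\pi_o(\fs_o)\neq0$. Hence $\varepsilon=1$ in~\eqref{eq:GLW}, and $\pi_o\circ\cup\circ\cap=0$. Equation~\eqref{eq:can} shows that $\cap$ is surjective, so again $\pi_o\circ\cup=0$. Thus $Z\subset\ker\pi_o$.

Conversely, $\cup$ takes a canonical generator to a combination, with non-zero coefficients, of two generators which differ by an exchange of adjacent opposite orientations. Such exchanges connect any two orientations of the same class. Hence $\Lee(L)/Z$ is spanned by one generator for each class. The images of these generators under $\pi_o$ are linearly independent, which proves the claim.

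Now let $\Sigma$ be as in~(3). Orient it, and let $o'$ be the orientation of its boundary. Since the components of $\hat\Sigma$ have zero self-intersection, the framing of $L$ extends over $\Sigma$, and $\pi_{o'}(\Sigma)=\pm\hat\Sigma$. Expand $\hat\Sigma$ into colored surfaces. By~\eqref{eq:closed}, the two colors of the undotted null-homologous sphere give opposite contributions. Hence $\Sigma\in\ker\pi_{o'}=\ker\pi_o$, and $\varphi_\gamma(\Sigma)=0$.
\end{proof}

\subsection{Adding a null-homologous sphere}

The last lemma is used only for closed $M$ in Theorem~\ref{th:taut}.

\begin{lemma}\label{lm:sph}
Let $\Psi_0$ be a cobordism from an $\alpha$-cable $L$ to an $\alpha$-cable $L\cup L'$, which is a disjoint union of $L\times I$ and a connected planar surface $S_0$ bounded by $L'$. Let $\Psi_1$ be $\Psi_0$ with a dot on $S_0$. Then $\varphi_\gamma\circ\Psi_0=0$ and $\varphi_\gamma\circ\Psi_1=\varphi_\gamma$.
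\end{lemma}

\begin{proof}
The sphere $\hat S_0$ is null-homologous, since both cables have class $\alpha$. Over $\FF_2$ the argument is the same as for $\psi_0$ and $\psi_1$.

Over $\QQ$, let $z_\pm$ be the value of $\varphi_\gamma$ on the image of $\fs_o$, $[o]=\gamma$, under $\Psi_0$ with $e_\pm$ placed on $S_0$. It suffices to show that $z_\pm=\pm\frac12\varphi_\gamma(\fs_o)$. We use the general form of the normalization~\eqref{eq:closed} from~\cite[Section~4]{RW}: for colored fillings with the same input links and labels, the multiple of the basis element depends on the surface only through the factor~\eqref{eq:closed}. The two fillings that we compare have the same input link $L$ with the label $\fs_o$. They differ by the null-homologous sphere $\hat S_0$ of color $\pm$, which contributes the factor $\pm\frac12$.
\end{proof}

\end{document}
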